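\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hol}{\mathsf{h}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\CC}{\mathsf{C}}
\newcommand{\hC}{\widehat{\mathsf{C}}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\WW}{\mathsf{W}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\Inf}{\mathbb{I}}
\newcommand{\Def}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}

\title{Uniform distribution of saddle connection lengths\\ on every flat surface}
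\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On every flat surface the lengths of the saddle connections are uniformly distributed modulo one. This answers a question of Chaika and Robertson. We deduce it from an equidistribution theorem for non-linear sections of a torus bundle over an arbitrary orbit closure.
\end{abstract}

\section{Introduction}

A \textbf{flat surface} is a closed Riemann surface $X$ of genus at least two with a non-zero holomorphic one-form $\omega$. Away from the set $\Sigma$ of zeroes, integrating $\omega$ gives Euclidean coordinates. A \textbf{saddle connection} is an oriented straight segment $v$ that meets $\Sigma$ exactly in its endpoints. Its \textbf{holonomy} is $\hol(v)=\int_v\omega\in\R^2$. The group $G=\mathrm{SL}(2,\R)$ acts on flat surfaces through their coordinates, and it transforms holonomies linearly.

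List the saddle connections as $v_1,v_2,\dots$ in order of non-decreasing length. Chaika and Robertson \cite{CR} proved that $\|\hol(v_j)\|$ is uniformly distributed modulo one for almost every surface, with respect to any ergodic $G$-invariant probability measure. They asked whether this is true of every surface. An appendix to their paper by El-Baz and Huang treats tori. Robertson \cite{RD} proved it for almost every surface in each $G$ orbit. We answer the question in full.

\begin{theorem}\label{thm:main}
For every flat surface the sequence $j\mapsto\|\hol(v_j)\|$ is uniformly distributed modulo one.
\end{theorem}

The proof also allows us to restrict directions, and to replace length by any non-linear homogeneous function.

\begin{theorem}\label{thm:count}
Every flat surface $\omega$ has a constant $c(\omega)>0$ with the following property. Let $N:\R^2\to\R$ be positively homogeneous of degree one, and $C^2$ with non-zero Hessian on an open cone of full measure. Then for all arcs $I\subset\mathsf{S}^1$ and all intervals $J\subset[0,1)$
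\[
\lim_{R\to\infty}\frac{|\{v\in\Lambda(\omega;R):\arg\hol(v)\in I,\ N(\hol(v))\bmod 1\in J\}|}{R^2}=c(\omega)\,|I|\,|J|.
\]
The same holds, with another constant, for the core curves of maximal cylinders.
\end{theorem}

Here $\Lambda(\omega;R)$ is the set of saddle connections of length at most $R$. The theorem applies to the $\ell^p$ norms for $1<p<\infty$. It fails for the $\ell^1$ norm on square-tiled surfaces. The statement about saddle connections extends to surfaces with marked points, on passing to a finite cover ramified at every preimage of a marked point. By unfolding it therefore covers the generalized diagonals of every rational polygon.

The proofs in \cite{CR,RD} average over small deformations of the surface. We instead renormalize, and record the fractional parts of all lengths as one point of a torus. This leads to Theorem~\ref{thm:equi}, an analogue for orbit closures of the theorem of Elkies and McMullen \cite{ElM} on non-linear horocycle sections. Their proof rests on Ratner's theorem, which is not available here. We use entropy estimates in its place.

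If the torus is forgotten, Theorem~\ref{thm:equi} says that expanding circles equidistribute in the orbit closure. That was proved on average in \cite{EMM}. It was proved outside a set of times of density zero in \cite{For21}, where the full statement is conjectured. Solan \cite{Sol} has announced a proof. We claim no priority for that statement, or for the case $J=[0,1)$ of Theorem~\ref{thm:count}. We do not assume it, since it comes out of the argument that we need for the torus.

We write
\[
g_t=\begin{bmatrix}e^t&0\\0&e^{-t}\end{bmatrix},\qquad
u_r=\begin{bmatrix}1&r\\0&1\end{bmatrix},\qquad
k_\theta=\begin{bmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{bmatrix}
\]
and $\chi(y)=e^{2\pi iy}$. The letters $C$ and $c$ denote large and small positive constants that may change from line to line. ``With high probability'' means with probability $1-o(1)$.

\section{Beginning the proof of Theorem~\ref{thm:main}}

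In this section we reduce Theorem~\ref{thm:main} to an equidistribution statement, and then to an entropy estimate. Fix a flat surface $\omega_0$. Rescaling $N$, we may assume that it has area one.

\subsection{The torus bundle}

By \cite{EM,EMM} the closure of $\mathrm{GL}^+(2,\R)\omega_0$ is an affine invariant submanifold. Take its preimage in the space of marked surfaces, and let $\tM$ be the irreducible component through a marking of $\omega_0$. The periods $(a,b)=(\mathrm{Re}\,\omega,\mathrm{Im}\,\omega)$ give a local diffeomorphism $\tM\to V\times V$ for a subspace $V\subset H^1(X,\Sigma;\R)$. The field of definition $K$ of $V$ is a totally real number field. The image $pV$ of $V$ in absolute cohomology is symplectic, and its Galois conjugates are in direct sum \cite{Wri,AEM,Fil16}.

Let $\CC$ be the $K$-dual of $V\cap H^1(X,\Sigma;K)$, and let $\HH\subset\CC$ be the symplectic subspace spanned by absolute cycles. Let $\CC_\Z$ be the $\mathcal{O}_K$-span of the image of $H_1(X,\Sigma;\Z)$, and put $\HH_\Z=\HH\cap\CC_\Z$. For any $K$-vector space $\WW$ write $\WW_\R=\WW\otimes_{\mathbb{Q}}\R=\bigoplus_\iota\WW_\iota$. The sum runs over the embeddings of $K$, and $\iota=1$ is the given one. Thus $\CC_1=V^*$, and every $x\in\tM$ has a holonomy map $\hol_x=(a,b):\CC_\R\to\R^2$ that factors through $\CC_1$.

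Identify $\HH_\R$ with its dual by the symplectic form. Then $a$ and $b$ restrict to vectors $\bar a,\bar b\in\HH_1$. They span the tautological plane $\TT_x$, and $\HH_\R=\TT_x\oplus\TT_x^\perp$.

Let $\Gamma$ be a torsion-free subgroup of finite index in the stabilizer of $\tM$ in the mapping class group. Choose it to act trivially on $\CC/\HH$ and on $\HH_\Z/3\HH_\Z$, so that its image in $\Sp(\HH)$ is torsion-free. Put $\M=\Gamma\backslash\tM$, and let $\mu$ be the affine probability measure on the unit-area locus. It is ergodic for $g_t$ and for $u_r$, and $G\omega_0$ is dense in its support. We use four known facts.

\begin{itemize}
\item[\textbf{F1.}] The Lyapunov exponents of $\mu$ on $\TT$ are $\pm1$. Those on $\TT^\perp$ satisfy $0<|\lambda|<1$ \cite{For02,Fil17}.

\item[\textbf{F2.}] The algebraic hull of $\CC_\iota$ consists of all automorphisms that act symplectically on $\HH_\iota$, act trivially on $\CC_\iota/\HH_\iota$ and, if $\iota=1$, preserve $\ker\hol_x$ \cite[Theorem~1.2]{EFW}. This group preserves every measurable $G$-invariant subbundle of a tensor construction on $\CC_\iota$.

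\item[\textbf{F3.}] For each proper, possibly empty, affine invariant submanifold $\mathcal{N}$ of the orbit closure there is a function $f_{\mathcal N}\ge1$, infinite exactly on $\mathcal N$ and with compact sublevel sets, such that
\[
f_{\mathcal N}(gx)\le C\|g\|^Cf_{\mathcal N}(x),\qquad
\int_{-2}^2f_{\mathcal N}(g_su_rx)\,dr\le Ce^{-cs}f_{\mathcal N}(x)+C\quad(s\ge0).
\]
The second bound also holds for circle averages. This follows from \cite[Proposition~2.13]{EMM} by iterating and taking lower semicontinuous envelopes.

\item[\textbf{F4.}] The representation of $G$ on $L^2(\mu)$ has a spectral gap \cite{AG}.
\end{itemize}

A \textbf{height function} is a finite sum of functions $f_{\mathcal N}$, one of which is $f_0=f_\emptyset$. Functions on the unit-area locus are extended to be scale invariant. A continuous $G$-equivariant vector bundle with a continuous norm is \textbf{tempered} if $|gw|\le C\|g\|^C|w|$. The flat-length norm on $H_1(X,\Sigma;\R)$ makes each quotient $\CC_\iota$ tempered, and so also its tensor constructions.

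Define torus bundles over $\M$ by
\[
\mathcal{Z}^{\mathrm{rel}}=\Gamma\backslash\big(\tM\times\Hom(\CC_\Z,\R/\Z)\big),\qquad
\mathcal{Z}=\Gamma\backslash\big(\tM\times\Hom(\HH_\Z,\R/\Z)\big),
\]
with $G$ acting on the first factor. Write $(a_\theta,b_\theta)$ for the periods of $k_\theta\omega_0$.

\begin{theorem}\label{thm:equi}
Let $I$ be a compact interval, and let $n\in C^2(I)$ be such that $n+n''$ never vanishes. Put $\xi_\theta=n(\theta)b_\theta+n'(\theta)a_\theta$. If $\theta$ is uniform in $I$, then as $t\to\infty$ the law of $(g_tk_\theta\omega_0,\xi_\theta)\in\mathcal{Z}^{\mathrm{rel}}$ converges to the measure that projects to $\mu$ and is Haar on the fibres.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:count} assuming Theorem~\ref{thm:equi}]
Put $n(\theta)=N(\sin\theta,\cos\theta)$. The Hessian of $N$ is non-zero exactly where $n+n''$ is, and $\xi_\theta$ is the differential of $N$ at $(\sin\theta,\cos\theta)$ composed with holonomy. For $j\in\Z$ and $\varphi\in C_c(\R\times(0,\infty))$ let
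\[
F_j(x,\xi)=\sum_v\varphi(\hol_x(v))\,\chi(j\xi(v)),
\]
summed over the saddle connections of $x$.

For $\mu$ almost every $x$, any two integral classes that are parallel on $x$ are parallel throughout $\tM$. Near such an $x$ the saddle connections and cylinders of bounded length do not change, so $F_j$ is continuous there. By \cite{EMa} the $L^{1+c}$ norms of $F_j$ on the circles $\theta\mapsto g_tk_\theta\omega_0$ are bounded. Theorem~\ref{thm:equi} therefore applies to $F_j$. The limit is zero if $j\ne0$. If $j=0$ it is a fixed positive multiple of $\int\varphi$, by the Siegel--Veech formula \cite{Vee}.

If $\varphi(g_tk_\theta\hol(v))\ne0$ then the direction of $v$ is within $O(e^{-2t})$ of $(\sin\theta,\cos\theta)$. Hence $\xi_\theta(v)=N(\hol(v))+O(e^{-3t})$. Moreover, uniformly in $w\in\R^2$,
\[
e^{2t}\int_0^{2\pi}\varphi(g_tk_\theta w)\,d\theta=\Psi(e^{-t}\|w\|)+o(1),
\qquad\text{where }\Psi(y)=\frac1y\int\varphi(y',y)\,dy'.
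\]
Every $\Psi\in C_c(0,\infty)$ arises in this way.

Take first $j=0$ and $n\equiv1$. Together with Masur's quadratic upper bound \cite{Mas}, this gives Theorem~\ref{thm:count} for $J=[0,1)$ and all arcs. Thin sectors and thin annuli can therefore be ignored. The case $j\ne0$ now shows that the sum of $\chi(jN(\hol(v)))$ over the members of $\Lambda(\omega;R)$ in any sector is $o(R^2)$. Weyl's criterion gives Theorem~\ref{thm:count}, and cylinders are treated in the same way. Theorem~\ref{thm:main} follows because only $o(R^2)$ saddle connections have length exactly $R$.
\end{proof}

\subsection{Coordinates and entropy}

Since $\xi'_\theta=(n+n'')a_\theta$, we have
\begin{equation}\label{eq:taylor}
\xi_{\theta+\delta}-\xi_\theta=O(\delta)\,a_\theta+O(\delta^2)\,b_\theta.
\end{equation}
Fix a weak limit $\nu$ of the measures in Theorem~\ref{thm:equi}, and use the same letter for its image in $\mathcal Z$. Every $g_t\nu$ is also such a limit. By F3 these are probability measures, and $\sup_{t\in\R}\int f\,d(g_t\nu)<\infty$ for each height function $f$. They are $u_r$-invariant: changing $\theta$ by $-re^{-2t}$ moves the surface by $u_r+o(1)$, and by \eqref{eq:taylor} it moves the fibre coordinate by $o(1)$.

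Let $\sigma$ be the law of $\mathrm{diag}(e^{t_1},e^{t_2})z$, where $z$ has law $\nu$ and $t_1,t_2$ are uniform in $[0,1]$, all independent. Put $\sigma_t=g_t\sigma$. These measures are again $u_r$-invariant. All estimates about them will be uniform in $t\in\R$.

We have $\mathcal Z=\widehat\Gamma\backslash(\tM\times\HH_\R)$, where $\widehat\Gamma=\Gamma\ltimes\HH_\Z^\vee$ and $\HH_\Z^\vee\subset\HH$ is the dual lattice. Choose a Borel lift $z\mapsto(x(z),\xi(z))$ with $\xi$ bounded and $x(z)$ depending only on the image of $z$ in $\M$. By F3 we may arrange that $x(z)$ is moved into a fixed compact set by an element of $G$ of norm at most $Cf_0(z)^C$. Our coordinates are
\[
Y=(a,b),\qquad Z=(a,b,\xi).
\]

Let $A(g,z)\in\widehat\Gamma$ carry $(gx(z),\xi(z))$ to the lift of $gz$, and put $A_s=A(g_s,z)$. We regard $(\gamma,\zeta)\in\widehat\Gamma$ as a matrix through its action
\[
(v,q)\mapsto(\gamma v-q\zeta,q)\qquad\text{on }\hC=\CC\oplus K,
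\]
and call $\gamma$ its \textbf{linear part}. The action preserves the lattice $(\CC_\Z+\HH_\Z^\vee)\oplus\mathcal O_K$. The word \textbf{integral} refers to this lattice and to those it induces on tensors. The symbol $\|\cdot\|$ denotes fixed Euclidean norms on the spaces $\WW_\R$. Temperedness gives
\begin{equation}\label{eq:tempered}
\|A(g,z)^{\pm1}\|\le C\big(\|g\|f_0(z)f_0(gz)\big)^C.
\end{equation}

The map $(v,q)\mapsto v+q\xi$ from $\hC_\R$ to $\CC_\R$ is equivariant. Composing it with $a$ and $b$ gives the \textbf{extended periods}
\[
\hat a=(a,a(\xi)),\qquad \hat b=(b,b(\xi))\qquad\text{in }\widehat V=V\oplus\R=(\hC_1)^*.
\]
They transform under $G$ exactly as $(a,b)$ does.

For a random vector $W$ in $\R^d$, let $[W]_\tau$ be the grid cube of side $e^{-\tau}$ containing it. Write $\Ent$ and $\Inf$ for Shannon entropy and mutual information. Put
\[
\Ent_\tau(W)=\Ent([W]_\tau),\qquad
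\Inf_\tau(W;W')=\Inf([W]_\tau;[W']_\tau),\qquad
\Def_\tau(W)=d\tau-\Ent_\tau(W).
\]
For our coordinates $\log^+\|W\|$ has exponential tails. So up to $O(1)$ the \textbf{deficiency} $\Def_\tau$ is non-negative and non-decreasing in $\tau$. If $\Def_\tau(W)=o(\tau)$, then any union of $e^{-\tau}$-cubes of volume at most $e^{-c\tau}$ has probability $o(1)$.

\begin{theorem}\label{thm:full}
There is a sequence $\ell\to\infty$ along which $\Def_\ell(Y)=o(\ell)$ under $\sigma_{-s}$, uniformly for $0\le s\le\ell$. If $\nu$ projects to $\mu$, the same is true of $Z$.
\end{theorem}

The passage from high dimension to equidistribution is a familiar one; compare \cite{BFLM,BH}.

\begin{proof}[Proof of Theorem~\ref{thm:equi} assuming Theorem~\ref{thm:full}]
For a test function $F$ put $F_s(z)=\int_0^1F(g_su_rz)\,dr$. Suppose first that $F$ is a smooth compactly supported function of the unit-area surface with $\int F\,d\mu=0$. By F4, $\|F_s\|_2\le Ce^{-cs}$. By \eqref{eq:tempered}, $F_s$ is $O(e^{Cs})$-Lipschitz on each compact set.

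Let $s$ be a small multiple of $\ell$. Within a compact set, the coordinates of the points where $|F_s|>\epsilon$ are covered by $e^{-\ell}$-cubes of total volume $O(e^{-cs})$. Hence $\int|F_s|\,d\sigma_{-s}\to0$. With $t=(t_1-t_2)/2$, invariance under $u_r$ gives
\[
\E\left|\int F\,d(g_t\nu)\right|\le\int|F_s|\,d\sigma_{-s}.
\]
So the left side vanishes, and $\int F\,d\nu=0$ by continuity in $t$. Thus $\nu$ projects to $\mu$.

It remains to treat $F(x,\xi)=\sum_{\gamma\in\Gamma}\psi(\gamma x)\chi(\xi(\gamma^{-1}v))$ for $v\in\CC_\Z\setminus\{0\}$. As $\{b(v)=0\}$ is $\mu$-null, we may take $\psi$ smooth with small support on which $b(v)\neq0$. Then
\[
F_s(x,\xi)=\sum_{w\in\Gamma v}m_w(x)\chi(\xi(w)),\qquad \sum_w|m_w|\le C,\qquad|m_w|\le Ce^{-2s}.
\]
The last bound holds because $w$ contributes only when $|b(w)|\ge ce^s$ and $|a(w)+rb(w)|\le Ce^{-s}$. The classes $w$ agree modulo $\HH_\Z$, so $|F_s|$ is a function on $\mathcal Z$. By Parseval its mean square on each fibre is $O(e^{-2s})$. The argument above, with $Z$ in place of $Y$, gives $\int F\,d\nu=0$.
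\end{proof}

When a parameter $L\to\infty$ is in force, we say that one random variable \textbf{determines} another if the entropy of the second given the first is $o(L)$. All scales and times will be $O(L)$. By \eqref{eq:tempered}, an event of probability $\delta$ then affects entropies by at most $O(\delta L)+O(1)$.

\begin{lemma}\label{lem:determine}
Let $\|g\|\le e^s$ and $\tau\ge Cs$. Then $[Y]_\tau$ determines the linear part of $A(g,z)$ and also $[Y(gz)]_{\tau-Cs}$. Likewise $[Z]_\tau$ determines $A(g,z)$ and $[Z(gz)]_{\tau-Cs}$.
\end{lemma}

\begin{proof}
We may assume that $z$ and $gz$ lie in a fixed compact set. At a cost of $O(1)$ we may name a period chart containing $x(z)$. Let $z'$ be another such point with the same chart and cube. The map $A(g,z)g$ sends the segment from $x(z)$ to $x(z')$ to a path from $x(gz)$ whose periods trace a short segment. That path stays in a chart around $x(gz)$. So the linear part of $A(g,z')A(g,z)^{-1}$ lies in a fixed finite set. If $\xi(z')$ is in the same cube as $\xi(z)$, the translation part does too.
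\end{proof}

The proof of Theorem~\ref{thm:full} has four steps. They occupy Sections~\ref{sec:dioph}--\ref{sec:prop} and are assembled in Section~\ref{sec:proof}.

\paragraph{Step 1: Diophantine estimate.} Non-trivial integral tensors grow along typical geodesics. Only this step uses the hypothesis $n+n''\neq0$.

\paragraph{Step 2: Periods.} At a suitable scale $L$, and at times much earlier than $-L$, the past and future of a geodesic are almost independent. So are $\hat a$ and $\hat b$. Since $u_r$ adds multiples of $\hat b$ to $\hat a$, this forces $\hat a$ to have full dimension unless $\hat b$ lies near few hyperplanes. Step~1 excludes that.

\paragraph{Step 3: Fibres.} Step~2 sees only the tautological part of $\xi$. To separate that part from the rest, we use that the stable subspace at $u_rx$ depends affinely on $r$ in $\TT$ and nowhere else.

\paragraph{Step 4: Propagation.} Dimension does not decrease in forward time, so it can be carried up to time zero.

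\section{Diophantine estimate}\label{sec:dioph}

We start from a large deviation bound of the kind found in \cite{CE,AAE}. It is proved in Appendix~\ref{app:ld}.

\begin{proposition}\label{prop:ld}
Let $W$ be a tempered bundle. Let $\lambda_+$ exceed its top Lyapunov exponent, and let $\lambda_-$ be less than the top exponent of every non-zero measurable $G$-invariant subbundle. There are $\alpha>0$ and a height function $f$ such that, for both signs,
\[
\int_{-1}^1\big(e^{-\lambda_\pm s}|g_su_rw|\big)^{\pm\alpha}\,dr\le Cf(x)
\]
for all $x$, all unit vectors $w\in W_x$ and all $s\ge0$.
\end{proposition}

Because $\sigma_t$ is $u_r$-invariant, we may apply this to a $\sigma_t$-random point by writing it as $u_rz$ with $r$ independent of $z$.

\begin{lemma}\label{lem:singular}
As $s\to\infty$, the following hold with high $\sigma_t$-probability.
\begin{enumerate}
\item[(i)] On $\widehat V$, with $\langle\cdot,\cdot\rangle$ the symplectic form pulled back from $pV$,
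\[
A_s=e^s\frac{\langle a,\cdot\rangle}{\langle a,b\rangle}\,\hat b(g_sz)+O(e^{(1-c)s}),\qquad
A_s^{-1}=e^s\frac{\langle\cdot,b(g_sz)\rangle}{\langle a,b\rangle}\,\hat a+O(e^{(1-c)s}).
\]
\item[(ii)] Let $r,r'$ be independent and uniform in $[0,1]$, and let $\lambda_1\ge\lambda_2\ge\cdots$ be the exponents of $\HH_\iota$. On $\HH_\iota$ the singular values of $A(g_su_r,z)$ are $e^{\lambda_is+o(s)}$. Those of $A(g_su_{r'},z)A(g_su_r,z)^{-1}$ are $e^{2\lambda_is+o(s)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
With high probability the fixed norms and the tempered norms agree up to $e^{o(s)}$ at all endpoints.

We have $A_s\hat a=e^{-s}\hat a(g_sz)$ and $A_s\hat b=e^s\hat b(g_sz)$. The map $(v,q)\mapsto(v+q\xi,q)$ identifies the symplectic complement of $\hat a,\hat b$ with the sum of a trivial line and the complement of $a,b$ in $V$. By F1 the latter bundle and its dual have top exponent less than one. So (i) follows from Proposition~\ref{prop:ld}.

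For (ii) put $\lambda=\lambda_1+\dots+\lambda_j$. Proposition~\ref{prop:ld} bounds the norm of $A(g_su_r,z)$ on $\bigwedge^j\HH_\iota$ by $e^{\lambda s+o(s)}$. As the matrix is symplectic, the same holds for its inverse. Let $W\subset\bigwedge^j\HH_\iota$ be an isotypic component for the algebraic hull with top exponent $\lambda$. By F2 it is continuous and self-dual, and all its non-zero invariant subbundles have top exponent $\lambda$. For most $r$, the lower bound for $W^*$ gives a vector of $W$ that $A(g_su_r,z)^{-1}$ stretches by $e^{\lambda s-o(s)}$. For most $r'$, the lower bound for $W$ shows that $A(g_su_{r'},z)$ stretches the result by as much again. This identifies the product of the $j$ largest singular values for every $j$.
\end{proof}

\begin{theorem}\label{thm:dioph}
Let $h\to\infty$ and $s/h\to\infty$. The following hold with high $\sigma_t$-probability.
\begin{enumerate}
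\item[(i)] No non-zero integral $w\in\hC$ has $\|w\|\le e^h$ and $\|A_sw\|\le e^h$.
\item[(ii)] Let $\RR\subset\End_K(\HH)$ be a $K$-subspace. If both $\RR$ and $A_s\RR A_s^{-1}$ are spanned by integral elements of norm at most $e^h$, then $\RR$ is invariant under conjugation by $\Sp(\HH)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\WW$ be $\CC$ or $\bigwedge^j\End_K(\HH)$. Call a vector \textbf{trivial} if it is zero in the first case, or fixed by $\Sp(\HH)$ in the second.

\emph{A splitting.} We write $\WW_\R=W^0_x\oplus W^1_x$ as follows. For tensors, $W_x^0$ is the sum over $\iota$ of the fixed spaces of the algebraic hull, and $W^1_x$ is the sum of the other isotypic components. For $\CC$ we take $W^0_x=0$, unless $\HH_1=\TT_x$. In that case we take $W^0_x=\CC_1\cap\ker\hol_x$ and $W^1_x=\HH_1\oplus\bigoplus_{\iota\ne1}\CC_\iota$.

The splitting is continuous and equivariant, and $W^0$ has a continuous $G$-invariant norm. For $\CC$ this norm comes from $W^0\cong\CC_1/\HH_1$. For tensors it comes from moving $\TT_x$ to a fixed plane by any symplectic map. By F1 and F2, every non-zero invariant subbundle of $W^1\cap\WW_\iota$ has positive top exponent. For $\CC$ this is because such a subbundle must meet $\HH_\iota$. So Proposition~\ref{prop:ld} applies to each summand of $W^1$ with some $\lambda_->0$. We use a tempered norm of the form $|w|=\max(|w^0|,|w^1|)$. In the case of $\CC$ we choose it to dominate $\|\hol_x\|$, with equality on $\TT_x$.

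A non-trivial integral $w$ has $w^1\ne0$ at $\omega_0$. Otherwise consider the surfaces $x$ for which $W_x^0$ contains a $\Gamma$-translate of $w$ with norm $|w|_{\omega_0}$. They form a closed invariant set containing $\omega_0$, hence all of $\M$. By Baire's theorem a single translate lies in $W^0_x$ for an open set of $x$. For $\CC$ its holonomy then vanishes identically, so it is zero. For tensors it is fixed by $\Sp(\TT_x)$ for an open set of planes, and these groups generate $\Sp(\HH_1)$.

\emph{The main bound.} To an integral $w=(v,q)\in\hC$ attach the vector $v+q\xi\in\CC_\R$, and put $|w|_z=\max(|v+q\xi|,\|q\|)$. Call $w$ trivial only if it is zero. For tensors read $q=0$ in what follows. We claim that for $Q\ge1$
\begin{equation}\label{eq:dioph}
g_t\nu\big(\{z:\text{some non-trivial integral }w\text{ has }|w|_z<Q\text{ and }|w|_{g_sz}<Q\}\big)\le CQe^{-cs}.
\end{equation}
The set is open. It is therefore enough to prove the bound, up to $o(1)$, for the curve of Theorem~\ref{thm:equi} at times $t\to\infty$ with $Q$ and $s$ fixed.

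Put $S=t+s$, and let $w$ be a witness for the direction $\theta$. Let $i\ge0$ be the least integer such that $|w|<Q$ at some time in $[i,i+1]$. Then $i\le t$, and $|w|\le CQ$ at time $i$. If $i\ge1$, the $W^1$ component has norm at least $Q$ at time $i$, because $q$ and the $W^0$ component have constant norm.

For each $i$ cut $I$ into arcs of length about $e^{-2i}$. Consider an arc with centre $\theta_0$, and put $x=g_ik_{\theta_0}\omega_0$. On this arc $g_Sk_\theta\omega_0$ differs from $g_{S-i}u_rx$ by a bounded element of $G$, where $r=-e^{2i}\tan(\theta-\theta_0)$. By \eqref{eq:taylor}, replacing $\xi_\theta$ by $\xi_{\theta_0}$ changes the attached vector by $O(Qe^{t'-4i})$ in the norm at any time $t'\ge i$. In particular there are at most $(CQf_0(x))^C$ possible witnesses on the arc. Fix $0<\epsilon<\lambda_-/12$. There are three cases.

\begin{itemize}
\item Suppose $q=0$ and $i=0$. There are finitely many such $w$, and each has $w^1\ne0$. By Proposition~\ref{prop:ld} they contribute $o(1)$.

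\item Suppose $q=0$ and $i\ge1$, or $q\ne0$ and $i\ge(\frac14-\epsilon)S$. Form the attached vector with $\xi_{\theta_0}$. Between times $i$ and $S$ its $W^1$ component grows by a factor of at most $Ce^{6\epsilon(S-i)}$. By Proposition~\ref{prop:ld} this happens on a proportion at most $Cf(x)e^{-c(S-i)}$ of the arc.

\item Suppose $q\ne0$ and $i<(\frac14-\epsilon)S$. The function $y(\theta)=a_\theta(v+q\xi_\theta)=a_\theta(v)\pm qn(\theta)$ satisfies $|y|\le Qe^{-S}$ in the direction in question. It also satisfies $y+y''=\pm q(n+n'')$, which is bounded away from zero. As a function of $\tan(\theta-\theta_0)$, the quotient $y/\cos(\theta-\theta_0)$ has second derivative $(y+y'')\cos^3(\theta-\theta_0)$. So the sublevel set has measure $O_Q(e^{-S/2})$. This is a proportion $O_Q(e^{-2\epsilon S})$ of the arc.
\end{itemize}

On each arc, sum over the possible witnesses and use $\min(1,\delta)\le\delta^{1/(C+1)}$. The resulting bounds are linear in $f(x)$, whose average over the arcs is bounded by F3. Summing over $i\le t$ gives $CQe^{-cs}+o(1)$. This proves \eqref{eq:dioph}, and (i) follows on taking $Q=e^{2h}$.

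\emph{Subspaces.} For (ii), let $w$ and $w'$ be the wedge products of small integral bases of the two spaces. They have norm at most $e^{Ch}$, and $A_sw=\beta w'$ for some $\beta\in K$. As $\beta^{-1}w=A_s^{-1}w'$ is integral, $\prod_\iota|\iota\beta|\le e^{Ch}$.

There are $e^{O(h)}$ non-zero integral tensors of norm at most $e^{Ch}$, and each of their components has norm at least $e^{-O(h)}$. By Proposition~\ref{prop:ld} and a union bound, with high probability $A_s$ shrinks none of these components by more than $e^{O(h)}$. Hence $|\iota\beta|\ge e^{-O(h)}$ for all $\iota$. The bound on the product now gives $\|A_sw\|\le e^{O(h)}$. By \eqref{eq:dioph}, $w$ is trivial.
\end{proof}

\section{Periods}\label{sec:periods}

Let $T\to\infty$ through powers of two, and let $m=m(T)\to\infty$ with $4^m\le\sqrt T$. In this section and the next, the law of $z$ is the average of $\sigma_t$ over the integers $t\in[-2T,-T]$. This law is $u_r$-invariant. For an integer $s=o(T)$ the map $g_s$ changes it by $o(1)$ in total variation, a property we call \textbf{stationarity}.

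\begin{theorem}\label{thm:periods}
There is $L\in[4^{-m}T,2^{-m}T]$ with $\Def_{cL}(Y)=o(L)$.
\end{theorem}

\subsection{Choosing a scale}

Fix a large constant $\kappa$, and then a much larger power of two $B$.

\begin{lemma}\label{lem:scale}
There is an integer $L\in[4^{-m}T,2^{-m}T]$ such that, with $\XX=[Y]_{5\kappa L}$ and $\XX'=[Y]_{4\kappa L}$,
\begin{gather}
\Inf(A_{-BL};A_{BL})=o(L),\label{eq:indep}\\
\Inf(A_{-L};A_L\mid\XX)=o(L),\qquad\Inf(A_{-L},A_L;\XX\mid\XX')=o(L).\label{eq:relindep}
\end{gather}
\end{lemma}

\begin{proof}
The functions $e_1(s)=\Ent(A_s)/s$ and $e_2(s)=\Ent(A_s\mid[Y]_{3\kappa s})/s$ are bounded by \eqref{eq:tempered}. We have $A(g_{2s},g_{-s}z)=A_sA_{-s}^{-1}$. Stationarity and Lemma~\ref{lem:determine} therefore give, up to $o(s)$,
\begin{align*}
2se_1(2s)&\le\Ent(A_{-s},A_s)\le\Ent(A_{-s})+\Ent(A_s)\le2se_1(s),\\
2se_2(2s)&\le\Ent(A_{-s},A_s\mid[Y]_{5\kappa s})\le\Ent(A_{-s},A_s\mid[Y]_{4\kappa s})\\
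&\le\Ent(A_{-s}\mid[Y]_{4\kappa s})+\Ent(A_s\mid[Y]_{4\kappa s})\le2se_2(s).
\end{align*}
So for $L=2^{-i}T$ with $m\le i\le2m$, both $e_1(BL)-e_1(2BL)$ and $e_2(L)-e_2(2L)$ are at least $-o(1)$. Their sums over $i$ telescope, so both are $o(1)$ for some $i$. For that $i$ the first chain at $s=BL$ and the second at $s=L$ consist of equalities up to $o(L)$.
\end{proof}

Fix this $L$. By Lemma~\ref{lem:singular}(i), $A_{BL}$ determines the direction of $\hat a$ to within $e^{-5\kappa L}$, and $A_{-BL}$ does the same for $\hat b$. The lengths of $\hat a$ and $\hat b$ carry the independent factors $e^{t_1},e^{t_2}$ from the definition of $\sigma$, and the accompanying change of lift has bounded entropy. So the pair of lengths has bounded deficiency given the directions. Thus \eqref{eq:indep} yields
\begin{equation}\label{eq:ab}
\Inf_{5\kappa L}(\hat a;\hat b)=o(L).
\end{equation}

\subsection{Avoiding subspaces}

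\begin{proposition}\label{prop:avoid}
Fix $\epsilon>0$ and $j<\dim\widehat V$. Let $\mathcal L$ be a set of $e^{o(L)}$ subspaces of $\widehat V$ of dimension $j$. With high probability, $\hat b$ is farther than $e^{-\epsilon L}$ from all of them.
\end{proposition}

\begin{proof}
We induct on $j$, for all $\epsilon$ at once. The case $j=0$ is clear. Suppose the statement fails for $j$ along a subsequence. Then there is a set $E$, contained in a fixed compact set and of probability bounded below, on which $\hat b$ is within $e^{-\epsilon L}$ of some $\Pi(z)\in\mathcal L$. Put $\rho=e^{-\epsilon L/3}$. Choose $k\to\infty$ and $h_i=k^3h_{i-1}$ so that $h_0/(1+\log|\mathcal L|)\to\infty$ and $h_k=o(L)$.

\emph{Equivariance.} With high probability, the following holds for every upper triangular $g$ with $\|g\|\le e^{h_k}$:
\begin{equation}\label{eq:equivariant}
z\in E\text{ and }gz\in E\quad\Longrightarrow\quad\mathrm{dist}\big(A(g,z)\Pi(z),\Pi(gz)\big)\le\rho.
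\end{equation}
Indeed, $\hat b$ is within $e^{-\epsilon L+o(L)}$ of both $\Pi(z)$ and $A(g,z)^{-1}\Pi(gz)$. If \eqref{eq:equivariant} fails, some unit functional vanishes on the second space and has norm at least $\rho e^{-o(L)}$ on the first. Then $\hat b$ is within $e^{-\epsilon L/2}$ of its kernel in $\Pi(z)$. This kernel has dimension $j-1$. It can be chosen in terms of two members of $\mathcal L$ and one of $e^{o(L)}$ matrices, so the inductive hypothesis applies.

\emph{An algebra.} Let $\Pi^\circ\subset\hC_1$ be the annihilator of $\Pi(z)$. Consider the integral $R\in\Hom_K(\hC,\HH)$ with $\|R\|\le e^h$ that send all unit vectors of $\Pi^\circ$ to within $e^h\rho$ of $\Pi^\circ$. Let $\RR_h(z)$ be their $K$-span. It increases with $h$ and has bounded dimension. So for some $i<k$ the equality $\RR_{h_i}(z)=\RR_{h_{i+1}}(z)$ holds on $E$ outside a set of probability $O(1/k)$.

Put $h=h_i$ and call the common value $\RR(z)$. It is closed under composition, since $\RR_h\RR_h\subset\RR_{3h}$. We will use without comment that, by Cramer's rule, linear algebra with its generators involves only numerators and denominators of size $e^{O(h)}$.

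\emph{Horocycle returns.} Put $Q=\lceil e^{ch}\rceil$. Fix $\Pi\in\mathcal L$, and consider the points of $\{z\in E:\Pi(z)=\Pi\}$ that return to this set under none of $u_Q,u_{2Q},\dots,u_{Q^2}$. They have probability at most $1/Q$. As $|\mathcal L|=o(Q)$, all points of $E$ outside a set of probability $o(1)$ have such a return $u_r$.

Put $\gamma=A(u_r,z)$. By \eqref{eq:tempered} and \eqref{eq:equivariant}, both $\gamma-1$ and $\gamma^{-1}-1$ lie in $\RR(z)$. The matrix $\gamma$ is not the identity on $\HH$, because it sends the long vector $p(a+rb)$ to a bounded one. Since $\Gamma$ has torsion-free image in $\Sp(\HH)$, the restriction of $\gamma-\gamma^{-1}$ to $\HH$ is a non-zero element of $\mathfrak{sp}(\HH)$.

\emph{Geodesic returns.} By stationarity there is a bounded positive multiple $s$ of $\lceil kh\rceil$ for which $E\cap g_{-s}E$ has probability bounded below. Choose $z$ in this set such that $z$ and $g_sz$ have all the properties above, and such that Theorem~\ref{thm:dioph} holds at $z$ with a large multiple of $h$ in place of $h$.

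Since $s=o(h_{i+1})$, property \eqref{eq:equivariant} gives $A_s\RR_h(z)A_s^{-1}\subset\RR_{h_{i+1}}(g_sz)$, and likewise in the other direction. So
\[
A_s\RR(z)A_s^{-1}=\RR(g_sz).
\]
By Theorem~\ref{thm:dioph}(ii), the algebra $\RR(z)|_\HH$ is $\Sp(\HH)$-invariant. It meets the irreducible module $\mathfrak{sp}(\HH)$, so it contains that module, and so it equals $\End_K(\HH)$.

Thus $\RR(z)$ is a left $\End_K(\HH)$-module. It therefore equals $\Hom_K(\hC/\mathsf N,\HH)$, where $\mathsf N$ is its common kernel.

Suppose $\mathsf N=0$. Then every linear map $\hC_1\to\HH_1$ of norm one sends the unit vectors of $\Pi^\circ\ne0$ to within $e^{O(h)}\rho$ of $\Pi^\circ$. So every unit vector of $\HH_1$ is exponentially close to $\Pi^\circ$, and $\bar b$ is exponentially small. This is impossible on a compact set.

Hence $\mathsf N$ contains an integral $w\neq0$ of norm $e^{O(h)}$. Choose $R\in\RR(g_sz)$ of norm $e^{O(h)}$ that is the identity on $\HH$. We have $A_sw-w\in\HH$ and $RA_sw=0$. So $A_sw=w-Rw$ also has norm $e^{O(h)}$, contrary to Theorem~\ref{thm:dioph}(i).
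\end{proof}

\subsection{Proof of Theorem~\ref{thm:periods}}

The next lemma shears stable displacements into unstable ones. It is a counterpart, at the level of dimension, of a central idea of \cite{EM}.

\begin{lemma}\label{lem:ahat}
$\Def_{5\kappa L}(\hat a)=o(L)$.
\end{lemma}

\begin{proof}
Put $\tau=5\kappa L$ and $d=\dim\widehat V$. Let $b_1,\dots,b_d$ be copies of $\hat b$ that are conditionally independent given $[\hat a]_\tau$. Round them to the $e^{-\tau}$ grid and write $\mathbf b$ for the tuple. By \eqref{eq:ab}, $\Inf([\hat a]_\tau;\mathbf b)=o(L)$.

We claim that $|\det\mathbf b|\ge e^{-\epsilon L}$ with high probability, for each $\epsilon>0$. If not, there are $j$ and $\delta>0$ such that, with probability at least $4\delta$, the vector $b_j$ is within $e^{-\delta L}$ of a hyperplane $\Pi$ chosen as a function of $b_1,\dots,b_{j-1}$. Now $\Inf(\Pi;b_j)=o(L)$ by \eqref{eq:ab}. So for some $\eta\to0$ with $\eta L\to\infty$ we have $\mathbb P(\Pi\mid b_j)\le e^{\eta L}\,\mathbb P(\Pi)$ with high probability. Consequently, for a set of values of $b_j$ of probability at least $\delta$, an independent copy of $\Pi$ passes within $e^{-\delta L}$ of $b_j$ with probability at least $\delta e^{-\eta L}$. A list of $\lceil e^{2\eta L}\rceil$ independent copies of $\Pi$ then contradicts Proposition~\ref{prop:avoid}.

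Let $r,r_1,\dots,r_d$ be uniform in $[0,1]$ and independent of everything else. We have $\hat a+r\hat b=A(u_r,z)^{-1}\hat a(u_rz)$, and $u_rz$ has the same law as $z$. Hence $\Ent_\tau(\hat a+r\hat b)\le\Ent_\tau(\hat a)+O(1)$. Given $\mathbf b$, the variables $\hat a,r_1b_1,\dots,r_db_d$ are independent. The Kaimanovich--Vershik inequality \eqref{eq:kv} gives
\[
\Ent_\tau\Big(\hat a+\sum_ir_ib_i\Bigm|\mathbf b\Big)-\Ent_\tau(\hat a\mid\mathbf b)
\le\sum_i\big(\Ent_\tau(\hat a+r_ib_i\mid\mathbf b)-\Ent_\tau(\hat a\mid\mathbf b)\big)+O(1)\le o(L).
\]
By the claim, the first term is at least $d\tau-o(L)$.
\end{proof}

In view of \eqref{eq:ab} and Lemma~\ref{lem:ahat}, it remains to show that the direction of $b$ has entropy $(\dim V-1)\tau-o(L)$ at some scale $\tau=cL$. Suppose not. By stationarity there is then a union $\mathcal B$ of $e^{-\tau}$-balls in the unit sphere, of volume at most $e^{-\epsilon L}$, that contains the direction of $b(g_Lz)$ on an event $E$ of probability bounded below. We may assume that on $E$ both $z$ and $g_Lz$ lie in a fixed compact set and Lemma~\ref{lem:singular}(i) holds.

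For $z\in E$ and a small constant $\delta$, consider the box
\[
\{(a',b'):\|a'-a\|\le e^{-\kappa L},\ \|b'-b\|\le\delta\}
\]
in a period chart at $x(z)$. The map $A_Lg_L$ sends $(a',b')$ to $(e^LA_La',e^{-L}A_Lb')$. By Lemma~\ref{lem:singular}(i) the image stays in a chart at $x(g_Lz)$. If $\tau/L$ is small enough, the direction of its second coordinate stays within $e^{-\tau}$ of $\mathcal B$.

As $g_L$ preserves volume on $\M$, the union of all these boxes has volume $O(e^{-\epsilon L})$. So the $e^{-\kappa L}$-neighbourhood of $a(E)$ has volume $O(e^{-\epsilon L})$. This contradicts Lemma~\ref{lem:ahat}. \qed

\section{Fibres}\label{sec:fibres}

We keep the random point $z$ and the scale $L$ of Section~\ref{sec:periods}.

\begin{theorem}\label{thm:fibres}
If $\nu$ projects to $\mu$, then $\Def_{cL}(Z)=o(L)$.
\end{theorem}

Up to area, the surface $x=x(z)$ now has law $\mu$, so Oseledets' theorem applies to it. Let $S_r\subset\HH_\R$ be the subspace contracted along $g_su_rx$ as $s\to+\infty$. Let $S_\infty$ be the subspace contracted along $g_{-s}x$; it is the same for $u_rx$ as for $x$. Any two of these rays stay a bounded distance from the two halves of the geodesic through $gx$, for some $g\in G$ independent of $x$. So by F1 any two of the subspaces are almost surely complementary.

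Let $\Phi_r:\HH_\R/S_\infty\to S_r$ be the resulting section, and put
\[
\beta=\xi\bmod S_\infty,\qquad\alpha_r=\xi-\Phi_r\beta\in S_\infty.
\]
The maps $\Phi_r$ respect the splitting $\TT\oplus\TT^\perp$. On $\TT$ we have $S_\infty\cap\TT=\R\bar b$ and $\Phi_r\bar a=\bar a+r\bar b$.

We want these subspaces to be constant given $\XX$. Each argument below uses finitely many matrices $A(g_su_r,z)$ with $|s|\le L$. We adjoin their linear parts to $\XX$, which costs $o(L)$ by Lemma~\ref{lem:determine}. We then adjoin a conditionally independent copy $x^*$ of $x$, which changes no conditional entropy. The surface $x^*$ has the same law as $x$ and the same linear parts. From now on all subspaces, and so $\alpha_r$ and $\beta$, are formed at $x^*$.

Put $\ell=cL$ with $c$ less than every positive exponent. The matrix $A_L=(\gamma,\zeta)$ confines $\xi$ to the set where $\gamma\xi+\zeta$ is bounded. So with $\XX$ it determines $[\alpha_0]_\ell$. Similarly $A_{-L}$ and $\XX$ determine $[\beta]_\ell$, and the two matrices together determine $[\xi]_\ell$. Apply \eqref{eq:relindep} at $u_rz$ and at $z$. For each fixed $r$ we get
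\begin{equation}\label{eq:alphabeta}
\Inf_\ell(\alpha_r;\beta\mid\XX)=o(L),\qquad\Inf([\xi]_\ell;[Y]_{5\kappa L}\mid\XX')=o(L).
\end{equation}
Write $h_+(\tau)=\Ent_\tau(\alpha_0\mid\XX)$ and $h_-(\tau)=\Ent_\tau(\beta\mid\XX)$. For $\tau\le\ell$ it follows that, up to $o(L)$,
\begin{equation}\label{eq:split}
\Ent_\tau(\xi\mid\XX')=\Ent_\tau(\xi\mid\XX)=h_+(\tau)+h_-(\tau),\qquad\Ent_\tau(\alpha_r\mid\XX)=h_+(\tau).
\end{equation}

\subsection{Balance}

\begin{lemma}\label{lem:balance}
$h_+(\ell)=h_-(\ell)+o(L)$.
\end{lemma}

\begin{proof}
The pair $\alpha_0,\alpha_1$ determines $\xi$, so \eqref{eq:split} gives $h_-(\ell)\le h_+(\ell)+o(L)$.

For the converse fix $\epsilon>0$. Put $s=\lfloor\epsilon L\rfloor$ and $J=[Cs,\ell-Cs]$. For $r=0,1$ let $\gamma_r$ be the linear part of $A(g_su_r,z)$, and let $\tau\in J$. Because $\xi$ is bounded, $\gamma_r$ and $[\xi(g_su_rz)]_\tau$ determine the translation part. Also $\XX$ determines the value of $\XX'$ at $g_su_rz$. By stationarity and \eqref{eq:split},
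\begin{equation}\label{eq:upper}
\Ent_\tau(\gamma_r\xi\mid\XX)\le h_+(\tau)+h_-(\tau)+o(L).
\end{equation}

Use an Oseledets basis for the geodesic joining the rays $r=0$ and $r=1$. Up to factors $e^{o(L)}$, the norms $\|\gamma_0\cdot\|$ and $\|\gamma_1\cdot\|$ weight the $i$th coordinate by $e^{\lambda_is}$ and $e^{-\lambda_is}$ respectively. Apply Lemma~\ref{lem:convex} conditionally on $\XX$, truncating at $s'=s\min|\lambda_i|$. The two truncated partitions record $[\alpha_r]_{\tau+s'}$ together with $[\beta]_{\tau-s'}$, for $r=0$ and $r=1$. By \eqref{eq:alphabeta} and \eqref{eq:upper},
\[
\int_J\big(h_+(\tau+s')+h_-(\tau-s')\big)\,d\tau\le\int_J\big(h_+(\tau)+h_-(\tau)\big)\,d\tau+Cs^2+o(L^2).
\]
The functions $h_\pm$ are Lipschitz up to $o(L)$ and are $o(L)$ at zero. So this says that
\[
s'\big(h_+(\ell)-h_-(\ell)\big)\le Cs^2+o(L^2).
\]
Divide by $s'$ and let $\epsilon\to0$.
\end{proof}

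\subsection{Separating the tautological plane}

For a triple $\mathbf r=(r,r',r'')$ put
\[
M_{\mathbf r}=\Phi_r-\Phi_{r+r'}-\Phi_{r+r''}+\Phi_{r+r'+r''}\in\Hom(\HH_\R/S_\infty,S_\infty).
\]
Its $\TT$-block vanishes, because $\Phi_r$ is affine in $r$ there.

\begin{lemma}\label{lem:second}
There is a sequence of triples $\mathbf r_1,\mathbf r_2,\dots$ such that, for almost every surface, some integer combination of the $M_{\mathbf r_i}$ has invertible $\TT^\perp$-block.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the smallest subspace containing $\Phi_r-\Phi_{r'}$ for almost all $r,r'$. Let $\mathcal K\subset\mathcal S$ be the smallest subspace containing almost all $M_{\mathbf r}$. Modulo $\mathcal K$, the measurable function $r\mapsto\Phi_r$ has vanishing second differences, so it is affine almost everywhere. Hence $\mathcal K$ has codimension one in $\mathcal S$, and it consists of all members of $\mathcal S$ with zero $\TT$-block.

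The flow $g_s$ only rescales $r$, so $\mathcal S$ is a $g_s$-invariant subbundle. It is therefore the sum of its Oseledets subspaces. By F1 the $\TT$-blocks have exponent $2$ and the $\TT^\perp$-blocks have smaller exponents. Thus $\mathcal S$, and hence $\mathcal K$, contains the $\TT^\perp$-block of $\Phi_r-\Phi_{r'}$ for almost all $r,r'$. That block is invertible because $S_r\cap S_{r'}=0$.

Choose the $\mathbf r_i$ independently with a positive density. By Fubini, for almost every choice the $M_{\mathbf r_i}$ span $\mathcal K$ at almost every surface. The determinant is a non-zero polynomial on $\mathcal K$, so it is non-zero at some integer combination.
\end{proof}

\begin{lemma}\label{lem:line}
$\Ent_\ell\big(\xi\bigm|[\xi\bmod\R\bar a]_\ell,\XX\big)\ge\ell-o(L)$.
\end{lemma}

\begin{proof}
Fix $\delta>0$. Outside an event of probability $\delta$, Lemma~\ref{lem:second} provides a combination $M$ of a fixed finite set of the $M_{\mathbf r_i}$, with bounded integer coefficients depending on $x^*$. We may assume that the inverse of its $\TT^\perp$-block is bounded, as are $(\Phi_0-\Phi_1)^{-1}$ and all the $\Phi_r$ involved. On the exceptional event put $M=0$.

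We have $\alpha_r=\alpha_0+(\Phi_0-\Phi_r)\beta$. Apply Lemma~\ref{lem:sums} for each value of $\XX$. Its error term has mean $o(L)$ by \eqref{eq:alphabeta} and Lemma~\ref{lem:balance}. To see this for the absolute difference of entropies, note that the first inequality in the proof of Lemma~\ref{lem:balance} holds for each value of $\XX$, up to the mutual informations in \eqref{eq:alphabeta}. We obtain
\[
\Ent_\ell(\alpha_0+M\beta\mid\XX)\le h_-(\ell)+o(L).
\]

The functional $a$ vanishes on $S_0$ and on $\TT^\perp$. So $\alpha_0$ and $\alpha_0+M\beta$ each determine $a(\xi)$. By \eqref{eq:ab} and Lemma~\ref{lem:ahat}, $\Ent_\ell(a(\xi)\mid\XX)=\ell-o(L)$. Let $\beta'$ be the $\TT^\perp$ component of $\beta$. Using \eqref{eq:alphabeta} again,
\begin{align*}
\Ent_\ell(\alpha_0+M\beta\mid\XX)&\ge\Ent_\ell(a(\xi)\mid\XX)+\Ent_\ell(M\beta\mid[\alpha_0]_\ell,\XX)-o(L)\\
&\ge\ell+\Ent_\ell(\beta'\mid\XX)-C\delta L-o(L).
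\end{align*}
The pair $(\alpha_0,\beta')$ records $\xi$ modulo $\R\bar a$. By the two displays its conditional entropy is at most $h_+(\ell)+h_-(\ell)-\ell+C\delta L+o(L)$. Compare this with \eqref{eq:split} and let $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fibres}}

Let $s$ be the integer part of a small multiple of $\ell$, and let $\tau$ be a small multiple of $s$. Put $z'=g_{-s}z$, $a'=a(z')$ and $d=\dim\HH_\R$. Condition on $\XX$ and on $[\xi\bmod\R\bar a]_\ell$. The linear part of $A_{-s}$ sends $\bar a$ to $e^s\bar a'$. So in the torus
\[
\xi(z')=\xi^0+ye^s\bar a'+O(e^{-\tau}),
\]
where $\xi^0$ is constant and $y$ lies in an interval of length $e^{o(L)}$. By Lemma~\ref{lem:line}, the relative entropy of $[y]_\ell$ with respect to the uniform law has mean $o(L)$.

The law of $a'$ is fixed and absolutely continuous. Every non-zero $v\in\HH_\Z$ with $\|v\|\le e^\tau$ has component at least $ce^{-C\tau}$ in $\HH_1$. So with high probability $|a'(v)|\ge e^{-s/2}$ for all such $v$.

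If $y$ were uniform, the Fourier coefficients of $ye^s\bar a'$ at these $v$ would thus be $O(e^{-s/2})$. Majorizing by a Fej\'er kernel, every $e^{-\tau}$-cube would have probability $O(e^{-d\tau})$. Relative entropy does not increase under maps, so
\[
\Ent_\tau(\xi(z')\mid\XX)\ge d\tau-o(L).
\]
Finally $\XX$ determines $[Y(z')]_\tau$, whose deficiency is $o(L)$ by Theorem~\ref{thm:periods}. So $\Def_\tau(Z(z'))=o(L)$, and stationarity completes the proof. \qed

\section{Propagation}\label{sec:prop}

The following estimate is modelled on the subcritical multislicing inequality of B\'enard and He \cite{BH}. In our setting it can be proved by comparing just two random directions.

\begin{theorem}\label{thm:prop}
Let $W$ be $Y$ or $Z$, and fix $k\ge1$. As $\ell\to\infty$, uniformly for $\ell\le t'-t\le k\ell$,
\[
\big(\Def_{\ell/2}(W)\text{ under }\sigma_{t'}\big)\le\big(\Def_\ell(W)\text{ under }\sigma_t\big)+o(\ell).
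\]
\end{theorem}

\begin{proof}
Fix a small $\epsilon>0$, and divide $[t,t']$ into at most $k/\epsilon$ steps of equal length $s\in[\epsilon\ell,2\epsilon\ell]$. Give $V$ the squared norm $\|v\|^2+e^{2C_1s}\|pv\|^2$, with $C_1$ a large constant. Let $q_*$ be the resulting Euclidean norm on the space in which $W$ lies.

Let $h_t(\tau)$ be the entropy of $W$ under $\sigma_t$ for a grid of $q_*$-cubes of side $e^{-\tau}$. It differs from $\Ent_\tau(W)$ by $O(s)$. With $J=[\ell/2,\ell]$ we will prove, for every $t$, that
\begin{equation}\label{eq:step}
\int_Jh_{t+s}\ge\int_Jh_t-Cs^2-o(\ell^2).
\end{equation}
Summing over the steps shows that the mean deficiency over $J$ rises by at most $Ck\epsilon\ell+o(\ell)$. The theorem follows, because deficiency is monotone in the scale and $\epsilon$ is arbitrary.

Let $z$ have law $\sigma_t$, and let $r,r'$ be independent and uniform in $[0,1]$. Given $r$, the point $g_su_rz$ has law $\sigma_{t+s}$. We have $W(g_su_rz)=F_rW(z)$ for an affine map $F_r$ made from $g_su_r$ and $A(g_su_r,z)$. Let $q_r$ be the pullback of $q_*$ by its linear part.

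Condition on $r,r'$ and let $\tau\in J$. By Lemma~\ref{lem:determine}, the $e^{-\tau}$-cube of any one of $W$, $F_rW$, $F_{r'}W$ determines both $F_r$ and $F_{r'}$. So up to $o(\ell)$ we may compute $2h_{t+s}(\tau)-2h_t(\tau)$ conditionally on these two maps. It is then the sum of the entropies of $W$ for $q_r$ and $q_{r'}$, less twice the entropy for $q_*$.

We claim that with high probability $q_*$ is within $o(s)$ of the midpoint of $q_r$ and $q_{r'}$ in the symmetric space of Euclidean norms. That space is non-positively curved, so the squared distance in question is at most
\[
\tfrac12\mathrm{dist}(q_*,q_r)^2+\tfrac12\mathrm{dist}(q_*,q_{r'})^2-\tfrac14\mathrm{dist}(q_r,q_{r'})^2.
\]
By Lemma~\ref{lem:singular}(ii), the corresponding expression is $o(s^2)$ on each $\HH_\iota$, and so also on $pV$. The same is plainly true for the action of $g_su_r$ on $\R^2$. The cocycle is trivial on $V\cap\ker p$. If $C_1$ is large, its off-diagonal block on $V$ changes the pulled-back norms by only a bounded factor. Midpoints commute with direct sums and tensor products, so the claim follows.

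In a suitable orthonormal basis for the midpoint, $q_r$ and $q_{r'}$ weight the coordinates by $e^{v_i}$ and $e^{-v_i}$, with $v_i=O(s)$. Lemma~\ref{lem:convex} with $s'=0$ gives \eqref{eq:step}.
\end{proof}

\section{Proof of main theorem}\label{sec:proof}

It remains to prove Theorem~\ref{thm:full}. Let $W=Y$, or let $W=Z$ and assume that $\nu$ projects to $\mu$. Choose $m(T)\to\infty$ so slowly that Theorem~\ref{thm:prop} still holds with $k=8^m$ for all $\ell\ge T^{1/3}$.

Theorem~\ref{thm:periods} or Theorem~\ref{thm:fibres} gives $\ell=cL$ with $\Def_\ell(W)=o(\ell)$ under the average of the $\sigma_t$ over the integers $t\in[-2T,-T]$. The entropy of this average exceeds the average of the entropies by at most $\log(T+1)=o(\ell)$. So $\Def_\ell(W)=o(\ell)$ under $\sigma_t$ for one such $t$.

For large $T$ and $0\le s\le\ell/2$ we have $\ell\le-s-t\le8^m\ell$. Theorem~\ref{thm:prop} therefore gives $\Def_{\ell/2}(W)=o(\ell)$ under $\sigma_{-s}$. This is Theorem~\ref{thm:full}, with $\ell/2$ in place of $\ell$. Theorems~\ref{thm:equi}, \ref{thm:count} and \ref{thm:main} follow. \qed

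\appendix

\section{Proof of Proposition~\ref{prop:ld} on large deviations}\label{app:ld}

We treat the lower sign. The upper sign is the same with the inequalities on growth reversed, and its first step is immediate. Choose $\eta>0$ so that every non-zero invariant subbundle has top exponent greater than $\lambda=\lambda_-+3\eta$. Let $P$ be the group generated by the $g_t$ and $u_r$. Write $\E$ for the average over $r\in[-2,2]$.

\emph{Every $P$-invariant probability measure on $\mathbb P(W)$ over $\mu$ has growth rate at least $\lambda$.} The growth rate is the integral of the forward Lyapunov exponent $\lambda(x,w)$. This function is $g_t$-invariant, so by the Mautner phenomenon it is $u_r$-invariant almost everywhere. It is also unchanged by lower triangular matrices. Hence almost every $(x,w)$ with $\lambda(x,w)\le\lambda$ has $w$ in
\[
\{w\in W_x:\lambda(gx,gw)\le\lambda\text{ for almost every }g\in G\}.
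\]
These subspaces form a $G$-invariant subbundle with top exponent at most $\lambda$. So that subbundle is zero.

\emph{There is a height function $f$ such that for each $R$ and all large $S$,}
\begin{equation}\label{eq:drift}
\E\log|g_Su_rw|\ge(\lambda_-+2\eta)S\qquad\text{whenever }f(x)\le R\text{ and }|w|=1.
\end{equation}
The proper affine invariant submanifolds can be listed as $\mathcal N_1,\mathcal N_2,\dots$ \cite[Proposition~2.16]{EMM}. Suppose the assertion fails for $f_0+f_{\mathcal N_1}+\dots+f_{\mathcal N_j}$. Average the points $g_tu_r(x,w)$ over $(t,r)\in[0,S]\times[-2,2]$ and pass to a limit of counterexamples. By F3 we get a $P$-invariant probability measure with growth rate at most $\lambda_-+2\eta$ that gives no mass to $\mathcal N_1,\dots,\mathcal N_j$.

By \cite{EM} its image in the stratum is an average of affine measures. If the assertion fails for every $j$, these images converge to the affine measure of the orbit closure \cite[Corollary~2.5]{EMM}. By ergodicity, the only $P$-invariant lift of that measure to $\M$ is $\mu$. A limit in $j$ then contradicts the previous paragraph.

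\emph{Conclusion.} Fix a large $R$, and then a large $S_0$ for which \eqref{eq:drift} holds. By F3, once $t\ge C\log f(x)$ we have $f(g_tu_rx)\le R$ outside a proportion $C/R$ of the values of $r$. Cut $[0,S]$ into blocks of length $S_0$. Apply \eqref{eq:drift} on each block, using $g_{S_0}u_{r'}g_tu_r=g_{t+S_0}u_{r+e^{-2t}r'}$. For all $x$ and $S$ this gives
\[
\E\log|g_Su_rw|\ge(\lambda_-+\eta)S-C\log f(x)-C.
\]
The left side is also at least $-CS-C$. By F3 and Jensen's inequality,
\[
\E\log\frac{f(g_Su_rx)}{f(x)}\le C-\min(cS,\log f(x)).
\]
Take $D$ large and then $S$ large, and consider
\[
\psi=\lambda_-S-\log|g_Su_rw|+D\log\frac{f(g_Su_rx)}{f(x)}.
\]
Whether or not $\log f(x)\le cS$, we have $\E\psi\le-1$. As $\psi$ is uniformly bounded, $\E e^{\alpha\psi}\le1$ for some $0<\alpha\le1/D$.

Iterate this with independent steps. The product of $j$ steps is $g_{jS}u_r$, where $r$ has density $1/4$ on $[-1,1]$. This proves the proposition for $s=jS$, and temperedness gives it for all $s$. \qed

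\section{Entropy inequalities}

The first inequality is a form of discrete convexity for submodular functions; compare \cite{Mur}. For a random vector $W$ in $\R^d$ and $v\in\R^d$, let $F(v)$ be the entropy of $(\lfloor e^{v_i}W_i\rfloor)_{i\le d}$, assumed finite. For an interval $J$ put $\bar F(v)=\int_JF(v+\tau\mathbf 1)\,d\tau$.

\begin{lemma}\label{lem:convex}
Suppose $|v_i|\le s$ for all $i$, and let $v'$ be obtained by truncating each $v_i$ to $[-s',s']$. Then
\[
\bar F(v)+\bar F(-v)\ge\bar F(v')+\bar F(-v')-O(s^2+|J|+1).
\]
\end{lemma}

\begin{proof}
Within the stated error we may use dyadic partitions, integer vectors, and a sum over $\tau$. Then $F$ is Lipschitz and satisfies $F(v)+F(w)\ge F(v\wedge w)+F(v\vee w)$.

Suppose $k=\max v_i\ge1$. Let $v''$ be obtained by lowering by one every entry equal to $k$. For $w=-v+(2k-1)\mathbf 1$ we have $v\wedge w=v''$ and $v\vee w=-v''+(2k-1)\mathbf 1$. Shifting $J$ by $2k-1$ changes the difference $\bar F(-v)-\bar F(-v'')$ by $O(k)$. So
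\[
\bar F(v)+\bar F(-v)\ge\bar F(v'')+\bar F(-v'')-O(k).
\]
The same step applies to $-v$. After $O(s)$ steps we reach $v'$.
\end{proof}

The remaining inequalities belong to the entropic Ruzsa calculus \cite{Tao}, with independence replaced by approximate independence. For discrete variables in an abelian group, submodularity gives
\[
\Ent(X_1,X_2,X_3)+\Ent(X_1+X_2+X_3)\le\Ent(X_1+X_2,X_3)+\Ent(X_1+X_3,X_2).
\]
Hence
\begin{equation}\label{eq:kv}
\Ent(X_1+X_2+X_3)+\Ent(X_1)\le\Ent(X_1+X_2)+\Ent(X_1+X_3)+\Big(\sum_i\Ent(X_i)-\Ent(X_1,X_2,X_3)\Big).
\end{equation}
For independent variables the last term vanishes, and this is the inequality of \cite{KV}.

\begin{lemma}\label{lem:sums}
Let $\alpha,\beta$ be random vectors in $\R^d$. Let $M_1,\dots,M_k$ be bounded linear maps with $M_1^{-1}$ bounded. Suppose that $\Delta\ge1$ bounds
\[
|\Ent_\ell(\alpha)-\Ent_\ell(\beta)|,\qquad\Inf_\ell(\alpha;\beta),\qquad\Inf_\ell(\alpha+M_i\beta;\beta)\quad(1\le i\le k).
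\]
Then $\Ent_\ell(\alpha+M\beta)\le\Ent_\ell(\alpha)+O(\Delta)$ for every bounded integer combination $M$ of the $M_i$.
\end{lemma}

\begin{proof}
Round $\alpha$, $\beta$ and then $P_i=M_i\beta$ to the grid. Put $h=\Ent(\alpha)$, and write $\lesssim$ for inequality up to $O(\Delta)$. We have $\Ent(\alpha+P_i)\lesssim\Ent(\alpha\mid\beta)\le h$ and $\Ent(P_1)\gtrsim h$. Let $\alpha'$ be a copy of $\alpha$ that is conditionally independent given $\beta$. The last term of \eqref{eq:kv} is then $O(\Delta)$ for separate functions of $\alpha$, $\alpha'$ and $\beta$.

Applying \eqref{eq:kv} to $(P_1,\alpha,\alpha')$ gives $\Ent(\alpha+\alpha')\lesssim\Ent(P_1+\alpha+\alpha')\lesssim h$. The pair $(\alpha+P_1,\alpha'+P_1)$ has entropy $\lesssim2h$, and entropy $\gtrsim h$ given $(\alpha,\alpha')$. Since $\alpha-\alpha'$ is a function of either pair, $\Ent(\alpha-\alpha')\lesssim h$ as well.

Now suppose that $P$ is a function of $\beta$ with $\Ent(\alpha+P)\lesssim h$. Applying \eqref{eq:kv} to $(\alpha,P,\mp\alpha')$ gives $\Ent(\alpha+P\mp\alpha')\lesssim h$. So the pair $(\alpha+P\mp\alpha',\alpha'+P_i)$ has entropy $\lesssim2h$, and entropy $\gtrsim h$ given $(\alpha,\beta)$. Since $\alpha+P\pm P_i$ is a function of either pair, its entropy is $\lesssim h$. The lemma follows by induction.
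\end{proof}

\end{document}
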